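# The existence of a Boolean algebra with the Grothendieck property but without the Nikodym property is independent of ZFC

Claude

*Autonomous unpublished manuscript*

**Abstract.** Boolean algebras with the Grothendieck property but without the Nikodym property were constructed by Talagrand under CH, by Sobota and Zdomskyy under $\mathfrak p=\mathfrak c$, and by Głodkowski and Widz by forcing. We show that their existence cannot be proved in ZFC. After adding more than $\mathfrak c$ random reals to any model, every Boolean algebra with the Grothendieck property has the Nikodym property. In such a model, every dense subalgebra of every Grothendieck space $C(K)$ is barrelled.

## 1. Introduction

All scalars are real. A Banach space is *Grothendieck* if every weak\*-convergent sequence in its dual is weakly convergent. A Boolean algebra $\mathbb B$ has the *Grothendieck property* if $C(\mathrm{St}(\mathbb B))$ is Grothendieck. It has the *Nikodym property* if every pointwise null sequence of bounded finitely additive measures on $\mathbb B$ is norm bounded.

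Schachermayer [10] showed that the Nikodym property does not imply the Grothendieck property. The converse question concerns the following statement.

> **(T)** There is a Boolean algebra with the Grothendieck property but without the Nikodym property.

The best previous results are these.

- Talagrand [13] proved (T) from CH.
- Sobota and Zdomskyy [11] proved (T) from $\mathfrak p=\mathfrak c$, hence from Martin's axiom.
- Głodkowski and Widz [4] proved that a $\sigma$-centered forcing adds a witness to (T) of size $\omega_1$. Their main theorem is that the existence of such a witness is consistent with $\neg$CH.
- In the other direction, Sobota and Żuchowski [12] proved that no algebra generated by an ideal of a $\sigma$-complete Boolean algebra witnesses (T).

Whether (T) is a theorem of ZFC is the central question of [4]. It is also recorded as open in [11] and [12]. We settle it, strengthening the consistency theorem of [4] to an independence theorem.

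**Theorem A.** *Every Boolean algebra with the Grothendieck property has the Nikodym property in each of the following situations:*

1. *after adding $\kappa>\mathfrak c^V$ random reals to an arbitrary model $V$ of ZFC, for instance $\omega_2$ random reals to a model of CH;*
2. *if Lebesgue measure extends to a countably additive measure on all subsets of $[0,1]$.*

*Consequently, if ZFC is consistent, then (T) is independent of ZFC $+\ \neg$CH. So is the existence of a witness to (T) of size $\omega_1$.*

The independence uses no large cardinals. Since the "balanced" algebras of [4] lack the Nikodym property, Theorem A also answers the last two questions of [4]: consistently, no balanced algebra, maximal or not, has the Grothendieck property.

In Section 2 we isolate a principle (R) that holds in both situations. The rest of the paper proves the following more general result.

**Theorem B.** *Assume (R). Let $K$ be a compact Hausdorff space such that $C(K)$ is Grothendieck. Let $\mathcal S\subseteq C(K,[0,1])$ be closed under products and have dense linear span in $C(K)$. If Radon measures $\mu_n$ on $K$ satisfy $\sup_n|\mu_n(f)|<\infty$ for all $f\in\mathcal S$, then $\sup_n\|\mu_n\|<\infty$.*

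**Outline.** Suppose $(\mu_n)$ is a counterexample. The Grothendieck property supplies members of $\mathcal S$ that correlate with prescribed sign patterns on small sets. The principle (R) turns these into measurable random functions. For three independent such functions and any $f\in\mathcal S$, the sequence $\mu_n(fg^1g^2g^3)$ is almost surely bounded. We average the measures $g^1g^2g^3\mu_n$ to obtain a bounded sequence of measures that tends to zero on $\mathcal S$ but is not uniformly integrable. This contradicts the Grothendieck property.

**Tools and credits.** Apart from textbook facts, we use Marton's inequality [6] in the following form. If $Q$ is a probability measure on $\{-1,1\}^m$ and $U$ is the uniform one, then $Q$ and $U$ have a coupling with expected Hamming distance at most $\sqrt{\frac m2\mathrm{KL}(Q\|U)}$. Here $\mathrm{KL}$ is relative entropy, with natural logarithms.

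Several other ideas are borrowed, though we prove what we need. The principle (R) is related to Carlson's measure extension theorem [2]. Lemma 3.1 uses the conditioning argument known as pinning or correlation rounding [8, 1]. The counting in Lemma 3.2 is in the spirit of Chang's lemma [3]. Lemma 3.4 is a change of density in the tradition of Lozanovskii and Maurey [9, 7].

## 2. The set-theoretic principle

Let $\mathbf C=\{-1,1\}^{\mathbb N}$, with its Haar measure. Write $P_{\mathcal E}$ for the orthogonal projection onto a closed subspace $\mathcal E$ of a Hilbert space.

> **(R)** Let $\mathcal H$ be a Hilbert space and let $\Phi:\mathbf C\to\mathcal H$ be any bounded function. Then there are a separable closed subspace $\mathcal H_0\subseteq\mathcal H$ and a Borel probability measure $\pi$ on $\mathbf C\times\mathcal H_0$, with first marginal the Haar measure, with the following property. If $\mathcal E\supseteq\mathcal H_0$ is a separable closed subspace, and a Borel set $W\subseteq\mathbf C\times\mathcal E$ contains $(e,P_{\mathcal E}\Phi(e))$ for every $e\in\mathbf C$, then $\pi$-almost every point lies in $W$.

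**Proposition 2.1.** *(R) holds in both situations of Theorem A.*

*Proof.* We may assume $\mathcal H=\ell_2(\Gamma)$ for an ordinal $\Gamma$.

(1) Force with the measure algebra of $\mathbf C^\kappa$, and let $c=(c_\xi)_{\xi<\kappa}$ be the generic point. We use standard facts about this forcing; see [5]. Fix a name $\dot\Phi$ forced to be a function $\mathbf C\to\ell_2(\Gamma)$.

Work in $V$. By ccc and Borel reading of names, for each $\alpha<\mathfrak c^+$ there are countable sets $\Gamma_\alpha\subseteq\Gamma$ and $S_\alpha\subseteq\kappa$ with $\alpha\in S_\alpha$, and a Borel map $F_\alpha:\mathbf C^{S_\alpha}\to\ell_2(\Gamma_\alpha)$, such that
$$\Vdash\ \dot\Phi(\dot c_\alpha)=F_\alpha(\dot c{\restriction}S_\alpha).$$
There is a set $Y\subseteq\mathfrak c^+$ of size $\mathfrak c^+$ on which $(S_\alpha)$ and $(\Gamma_\alpha)$ are $\Delta$-systems, with roots $S$ and $\Gamma_*$. We may assume that $Y\cap S=\emptyset$ and that all the sets $S_\alpha\setminus S$, $\alpha\in Y$, have the same size $d\le\omega$.

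Enumerate each $S_\alpha\setminus S$ in type $d$, starting with $\alpha$, and put $\mathcal H_0=\ell_2(\Gamma_*)$. Then each $P_{\mathcal H_0}F_\alpha$ becomes a Borel map $\mathbf C^S\times\mathbf C^d\to\mathcal H_0$. There are at most $\mathfrak c$ such maps. After shrinking $Y$, they all equal a single map $F$.

In the extension, put $s=c{\restriction}S$ and $t_\alpha=c{\restriction}(S_\alpha\setminus S)\in\mathbf C^d$. Let $\pi$ be the image of the Haar measure of $\mathbf C^d$ under $t\mapsto(t(0),F(s,t))$.

Let $\mathcal E$ and $W$ be as in (R). The space $\mathcal E$ is supported on countably many coordinates, and the sets $\Gamma_\alpha\setminus\Gamma_*$ are disjoint. So $P_{\mathcal E}\Phi(c_\alpha)=F(s,t_\alpha)$ for all $\alpha\in Y$ outside a countable set $Y_0$. By ccc we may take $Y_0\in V$. Thus the Borel set
$$N=\{t:(t(0),F(s,t))\notin W\}$$
contains no $t_\alpha$ with $\alpha\in Y\setminus Y_0$. We must show that $N$ is null.

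For some countable $T\subseteq\kappa$ in $V$, the set $N$ is the section at $c{\restriction}T$ of a Borel subset of $\mathbf C^T\times\mathbf C^d$ coded in $V$. Choose in $V$ distinct $\alpha_n\in Y\setminus Y_0$ with $(S_{\alpha_n}\setminus S)\cap T=\emptyset$. By independence and Fubini's theorem, the event "the section has positive measure and contains no $t_{\alpha_n}$" is null. This event is coded in $V$, so the generic point avoids it. Hence $N$ is null.

(2) The Haar measure extends to a countably additive measure $\mathfrak m$ on all subsets of $\mathbf C$. Since $\Phi$ is bounded, the set
$$\Gamma_*=\Big\{\gamma:\int\Phi(e)_\gamma^2\,d\mathfrak m(e)>0\Big\}$$
is countable. Put $\mathcal H_0=\ell_2(\Gamma_*)$, and let $\pi$ be the image of $\mathfrak m$ under $e\mapsto(e,P_{\mathcal H_0}\Phi(e))$. For each separable $\mathcal E\supseteq\mathcal H_0$ we have $P_{\mathcal E}\Phi=P_{\mathcal H_0}\Phi$ $\mathfrak m$-almost everywhere. This gives (R). ∎

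## 3. Probabilistic estimates

This section is in ZFC. Fix a probability space $(K,\lambda)$ and put
$$\mathcal U=\{f\in L_2(\lambda):0\le f\le1\}.$$
A *random function* is a Borel random element $g$ of a closed separable subset of $\mathcal U$. We fix representatives so that $(g,x)\mapsto g(x)\in[0,1]$ is jointly measurable on that subset.

For $0<\theta\le1/20$ define
$$\tau=\theta^4,\qquad \ell=1+\lceil16\tau^{-3}\rceil,\qquad \Lambda=\ell^2\tau^{-2},\qquad p=\theta^2/\Lambda,\qquad \zeta=\theta\tau p^2.$$
These numbers depend only on $\theta$, and $\Lambda\zeta\le\tau$.

A **$(\theta,m)$-frame** consists of:

- a probability measure $\rho\ll\lambda$ with $\lambda\le2\rho$;
- disjoint sets $A_1,\dots,A_m$ with $\rho(A_i)=\theta/m$, whose union is denoted $H$;
- measurable functions $R_1,\dots,R_m:K\to[-1,1]$ with $\int|R_i|\,d\rho\le\zeta$.

A **probe** for this frame is a random triple $(\varepsilon,g,\tilde g)$ with the following properties. The vector $\varepsilon$ is uniform on $\{-1,1\}^m$. The random functions $g$ and $\tilde g$ have the same law, called the *law of the probe*. Their difference $D=g-\tilde g$ satisfies
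$$\iint\sum_i|R_i(x)R_i(y)|\,\big(\mathbb E[D(x)D(y)]\big)^2\,d\rho(x)\,d\rho(y)\le\tau p^2.\tag{1}$$

For a probe, write
$$\widehat D_i(x)=\mathbb E[\varepsilon_iD(x)],\qquad \alpha_{ij}(x,y)=\mathbb E[\varepsilon_i\varepsilon_jD(x)D(y)].$$
These are bounded by $1$ in absolute value. Bessel's inequality gives
$$\sum_i\widehat D_i(x)^2\le1,\qquad\sum_{i\ne j}\alpha_{ij}(x,y)^2\le2,\tag{2}$$
where the second sum is over ordered pairs.

The first lemma produces probes.

**Lemma 3.1.** *Fix a $(\theta,m)$-frame with $\theta m\ge1$. Let $g$ be a random function and $e$ a random element of $\{-1,1\}^m$ on the same space. Suppose $\mathbb P(e=v)\le2^{\theta m}2^{-m}$ for all $v$. Then, on an enlarged probability space, there is a probe $(\varepsilon,g,\tilde g)$ such that $\tilde g$ is independent of $\varepsilon$ and*
$$\frac1m\sum_i\mathbb E|e_i-\varepsilon_i|\le3\sqrt\theta.$$

*Proof.* Put $T=\lceil\theta m\rceil\le2\theta m$, $q=(\frac1m\sum_iR_i^2)^{1/2}$ and $\sigma=q\rho$. Then $\sigma(K)^2\le\int q^2\,d\rho\le\zeta$. We first find a function $Y$ of $g$, with at most $2^T$ values, such that
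$$\iint\mathbb E\big[\operatorname{Cov}(g(x),g(y)\mid Y)^2\big]\,d\sigma(x)\,d\sigma(y)\le\frac{\zeta}{4T}.\tag{3}$$
We may assume $\sigma\ne0$. Sample pairs $(x_t,u_t)$, $0\le t\le T$, independently from the product of $\sigma/\sigma(K)$ and Lebesgue measure on $[0,1]$. Treat the sample as a parameter, and write $\operatorname{Av}$ for the average over it. Put
$$G_t=\mathbf 1_{\{u_t<g(x_t)\}},\qquad Y_t=(G_1,\dots,G_t),\qquad v_t=\operatorname{Av}\mathbb E\operatorname{Var}(G_0\mid Y_t)\in[0,1/4].$$
By Cauchy–Schwarz, and then Jensen's inequality in $u_0$ and $u_{t+1}$,
$$\begin{aligned}
v_t-v_{t+1}&=\operatorname{Av}\mathbb E\operatorname{Var}\big(\mathbb E[G_0\mid Y_{t+1}]\,\big|\,Y_t\big)\\
&\ge\operatorname{Av}\mathbb E\big[\operatorname{Cov}(G_0,G_{t+1}\mid Y_t)^2\big]\\
&\ge\operatorname{Av}\mathbb E\big[\operatorname{Cov}(g(x_0),g(x_{t+1})\mid Y_t)^2\big].
\end{aligned}$$
For some $t<T$ the left side is at most $1/(4T)$. Fixing suitable values of $(x_1,u_1),\dots,(x_t,u_t)$ gives (3) with $Y=Y_t$.

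The law of $e$ given $Y=y$ has relative entropy at most $\log(2^T/\mathbb P(Y=y))$ with respect to the uniform law. The average of this over $y$ is at most $2T\log2$. Apply Marton's inequality conditionally on $Y$, and then Jensen's inequality. We obtain a uniform $\varepsilon$, independent of $Y$, whose expected Hamming distance from $e$ is at most $\sqrt{mT}\le m\sqrt{2\theta}$. This gives the asserted bound.

Given $(e,g,\varepsilon)$, draw $\tilde g$ from the conditional law of $g$ given $Y$. Then $\tilde g$ has the law of $g$. It is independent of $\varepsilon$ because $Y$ is. Finally,
$$\mathbb E[D(x)D(y)]=2\,\mathbb E\operatorname{Cov}(g(x),g(y)\mid Y),\qquad\sum_i|R_i(x)R_i(y)|\le m\,q(x)q(y).$$
By (3), the left side of (1) is at most $m\zeta/T\le\zeta/\theta=\tau p^2$. ∎

The next lemma says that the indices of large coefficients $\alpha_{ij}(x,y)$ usually lie in short lists attached to $x$ and $y$. The length of the lists does not depend on $m$.

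**Lemma 3.2.** *For a probe, let*
$$V(x,y)=\{i:|\alpha_{ij}(x,y)|\ge\tau\text{ for some }j\ne i\}.$$
*There are sets $L(x)\subseteq\{1,\dots,m\}$, measurable in $x$, such that $|L(x)|\le\Lambda$ and the set*
$$W=\{(x,y):V(x,y)\not\subseteq L(x)\cup L(y)\}$$
*has $\rho\otimes\rho$-measure at most $\tau$.*

*Proof.* We first show that, for all $x_1,\dots,x_\ell\in K$,
$$\Big|\bigcup_{a<b}V(x_a,x_b)\Big|\le4\ell\tau^{-2}.\tag{4}$$
Join $i\ne j$ by an edge if $|\alpha_{ij}(x_a,x_b)|\ge\tau$ for some $a<b$. Take a spanning forest of this graph, with $s$ edges. The left side of (4) counts the non-isolated vertices, so it is at most $2s$.

For each edge $\{i,j\}$ of the forest choose a witnessing pair $a<b$, and put
$$F(z)=\sum_{\{i,j\}}\operatorname{sgn}\big(\alpha_{ij}(x_a,x_b)\big)\,z_az_b\,\varepsilon_i\varepsilon_j,\qquad z\in[-1,1]^\ell.$$
This function is affine in each coordinate, so it attains its maximum at a vertex of the cube. The products $\varepsilon_i\varepsilon_j$ along the edges of a forest are independent uniform signs. So at each vertex, $F$ is a sum of $s$ independent uniform signs. The usual subgaussian maximal inequality gives
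$$s\tau\le\mathbb E\,F(D(x_1),\dots,D(x_\ell))\le\mathbb E\max_{z\in\{-1,1\}^\ell}F(z)\le\sqrt{2s\ell\log2}.$$
Hence $s\le2\ell\tau^{-2}$, which proves (4).

Put $N=\binom\ell2$ and
$$L(x)=\big\{i:\rho\{y:i\in V(x,y)\}\ge1/N\big\}.$$
By (2), $|V(x,y)|\le2\tau^{-2}$. So $|L(x)|\le2N\tau^{-2}\le\Lambda$.

Let $W_i=\{(x,y):i\in V(x,y)\setminus(L(x)\cup L(y))\}$, and let $w_i$ be its measure. The set $W_i$ is symmetric, and all its sections have measure at most $1/N$.

Sample $x_1,\dots,x_\ell$ independently from $\rho$. Each of the $N$ events $\{(x_a,x_b)\in W_i\}$, $a<b$, has probability $w_i$. The intersection of any two has probability at most $w_i/N$. By Bonferroni's inequality, their union has probability at least $Nw_i/2$. Summing over $i$ and using (4), we get
$$\sum_iw_i\le\frac{8\ell}{N\tau^2}=\frac{16}{(\ell-1)\tau^2}\le\tau.$$
Since $W=\bigcup_iW_i$, this finishes the proof. ∎

From three probes we now build an operator that is not small, but is small on functions vanishing on a certain small set.

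**Proposition 3.3.** *Let $(\varepsilon^t,g^t,\tilde g^t)$, $t=1,2,3$, be independent probes for a $(\theta,m)$-frame; superscripts indicate the probe. Put $u_i=R_i\widehat D^1_i\widehat D^2_i\widehat D^3_i$. Suppose that*
$$0<c\le1,\qquad\theta\le c^2/800,\qquad\sum_i\int_{A_i}|u_i|\,d\rho\ge c\theta.$$
*For $I\subseteq\{1,\dots,m\}$ and $f\in L_\infty(\lambda)$ define the random variable*
$$\Psi_If=\frac1{p\theta}\sum_{i\in I}\varepsilon^1_i\varepsilon^2_i\varepsilon^3_i\int fR_i\,D^1D^2D^3\,d\rho.\tag{5}$$
*Then there are $I$, a set $Z\subseteq K$ with $\rho(Z)\le\theta$, and a function $f^*$ with $|f^*|\le\mathbf 1_H$, such that:*

- (a) $\mathbb P(|\Psi_If^*|\ge c/4)\ge c^2/100$;
- (b) $\mathbb E(\Psi_If)^2\le\theta$ *whenever* $|f|\le\mathbf 1_{K\setminus Z}$.

*Proof.* By independence,
$$(p\theta)^2\,\mathbb E(\Psi_If)^2=\sum_{i,j\in I}\iint f(x)f(y)R_i(x)R_j(y)\,\alpha^1_{ij}\alpha^2_{ij}\alpha^3_{ij}\,d\rho\,d\rho.$$
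Let $|f|\le1$. We have $|\alpha^1_{ii}\alpha^2_{ii}\alpha^3_{ii}|\le\frac12\big((\alpha^1_{ii})^2+(\alpha^2_{ii})^2\big)$. So by (1), the diagonal terms contribute at most $\tau p^2$. Hence
$$(p\theta)^2\,\mathbb E(\Psi_If)^2\le\tau p^2+\sum_{\substack{i,j\in I\\i\ne j}}\iint|f(x)f(y)R_i(x)|\,|\alpha^1_{ij}\alpha^2_{ij}\alpha^3_{ij}|\,d\rho\,d\rho.\tag{6}$$
Also, (2) gives the pointwise bounds
$$\sum_{i\ne j}|\alpha^2_{ij}\alpha^3_{ij}|\le2,\qquad\sum_i|u_i|\le1.\tag{7}$$
Choose $I$ at random, independently of the probes, by including each index independently with probability $p$.

*Upper bound.* Apply Lemma 3.2 to the first probe, and put $Z_I=\{x:L(x)\cap I\ne\emptyset\}$. The mean of $\rho(Z_I)$ is at most $p\Lambda=\theta^2$. For $i\ne j$ put
$$b_{ij}=\iint\mathbf 1_{\{i\notin L(x)\}}|R_i(x)|\,|\alpha^1_{ij}\alpha^2_{ij}\alpha^3_{ij}|\,d\rho\,d\rho.$$
If $i\notin L(x)$, then $i\notin V(x,y)$, or $(x,y)\in W$, or $i\in L(y)$. Therefore
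$$\mathbf 1_{\{i\notin L(x)\}}|R_i(x)\,\alpha^1_{ij}(x,y)|\le\tau+\mathbf 1_W(x,y)+\sum_{i'\in L(y)}|R_{i'}(x)|.$$
The right side does not depend on $i$ or $j$, and its integral is at most $2\tau+\Lambda\zeta\le3\tau$. By (7), $\sum_{i\ne j}b_{ij}\le6\tau$.

If $|f|\le\mathbf 1_{K\setminus Z_I}$, then (6) gives
$$\mathbb E(\Psi_If)^2\le B_I:=(p\theta)^{-2}\Big(\tau p^2+\sum_{i,j\in I,\ i\ne j}b_{ij}\Big).$$
The mean of $B_I$ is at most $7\tau/\theta^2=7\theta^2$. Call $I$ *good* if $\rho(Z_I)\le\theta$ and $B_I\le\theta$. By Markov's inequality, $I$ fails to be good with probability at most $8\theta\le c^2/100$.

*Lower bound.* Put $f_I=\sum_{i\in I}\mathbf 1_{A_i}\operatorname{sgn}u_i$ and $X=\Psi_If_I$. Take expectations over both $I$ and the probes. By (7),
$$\mathbb EX=\frac1{p\theta}\Big(p\sum_i\int_{A_i}|u_i|\,d\rho+p^2\sum_{i\ne j}\int_{A_i}u_j\operatorname{sgn}u_i\,d\rho\Big)\ge c-p\ge\frac c2.$$
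Since $|f_I|\le\mathbf 1_H$ and $\rho(H)=\theta$, (6) and (7) give
$$\mathbb EX^2\le(p\theta)^{-2}(\tau p^2+2p^2\theta^2)\le3.$$
By Cauchy–Schwarz, $c/2\le c/4+\sqrt{3\,\mathbb P(X\ge c/4)}$. So $\mathbb P(X\ge c/4)\ge c^2/48$.

Since $\frac1{48}-\frac1{100}>\frac1{100}$, some good $I$ satisfies (a) with $f^*=f_I$. Take $Z=Z_I$. ∎

The norm of $\Psi_I$ may be large. The last lemma of this section extracts from such an operator a functional of controlled norm.

**Lemma 3.4.** *Let $(\Omega,\mathbb P)$ be a probability space, let $\psi\in L_1(\mathbb P\otimes\lambda)$, and put $\Psi f(\omega)=\int f(x)\psi(\omega,x)\,d\lambda(x)$. Suppose that $\mathbb E\min(1,|\Psi f_0|)\ge b>0$ for some $|f_0|\le1$. Then there is a signed measure $\nu\ll\lambda$ with $b/7\le\|\nu\|\le\sqrt2$ such that, for all $|f|\le1$ and $\eta>0$,*
$$|\nu(f)|\le\mathbb E|\Psi f|\qquad\text{and}\qquad|\nu(f)|\le\eta+\sqrt{2\,\mathbb P(|\Psi f|>\eta)}.\tag{8}$$

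*Proof.* For $a\in L_\infty(\mathbb P)$ put
$$N(a)=\sup_{|f|\le1}\mathbb E|a\,\Psi f|=\sup_{|s|\le1}\Big\|\int a(\omega)s(\omega)\psi(\omega,\cdot)\,d\mathbb P(\omega)\Big\|_{L_1(\lambda)}.$$
Let $M(a)$ be the supremum of $\sum_lN(a\mathbf 1_{S_l})^2$ over finite measurable partitions $(S_l)$ of $\Omega$.

For $v_l\in L_1(\lambda)$, the Khintchine and Minkowski inequalities give $\sum_l\|v_l\|_1^2\le3\max_\pm\|\sum_l\pm v_l\|_1^2$. Applying this to $v_l=\int_{S_l}as\psi\,d\mathbb P$, we get
$$N(a)^2\le M(a)\le3N(a)^2.$$
The functional $M$ is convex, homogeneous of degree two, and monotone in $|a|$. It also satisfies $M(a\mathbf 1_S)+M(a\mathbf 1_{\Omega\setminus S})\le M(a)$.

Consider $M(a)-\mathbb E\log a$ on the weakly compact set $\{0\le a\le1\}\subseteq L_2(\mathbb P)$. It is convex and finite at $a=1$. It is norm lower semicontinuous, by dominated convergence and Fatou's lemma, and hence weakly lower semicontinuous. Let $a$ be a minimizer.

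First halve $a$ on a measurable set $S$. The new value of $M$ is at most
$$\tfrac12M(a)+\tfrac12M(a\mathbf 1_{\Omega\setminus S})\le M(a)-\tfrac12M(a\mathbf 1_S).$$
Minimality gives $\frac12M(a\mathbf 1_S)\le\mathbb P(S)\log2$. Thus
$$N(a\mathbf 1_S)\le\sqrt{2\,\mathbb P(S)}.\tag{9}$$

Next double $a$ on $S_0=\{a\le1/2\}$. The new value of $M$ is at most $4M(a)$. Minimality gives $\mathbb P(S_0)\log2\le3M(a)\le9N(a)^2$. So $\mathbb P(S_0)\le\sqrt{\mathbb P(S_0)}\le4N(a)$, and
$$b\le\mathbb P(S_0)+2\,\mathbb E|a\,\Psi f_0|\le6N(a).$$
We can therefore choose $|s|\le1$ so that $\nu(f)=\mathbb E[as\,\Psi f]$ has norm at least $b/7$. The first bound in (8) holds because $|as|\le1$. The second follows from (9) with $S=\{|\Psi f|>\eta\}$. Taking $S=\Omega$ in (9) gives $\|\nu\|\le\sqrt2$. ∎

## 4. Proof of Theorem B

Suppose the conclusion fails. After passing to a subsequence, $0<\|\mu_n\|\to\infty$. Put $\lambda=\sum_{n\ge1}2^{-n}|\mu_n|/\|\mu_n\|$, and write $\mu_n/\|\mu_n\|=r_n\lambda$. For $f\in L_\infty(\lambda)$ let
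$$\|f\|_*=\sup_n|\mu_n(f)|\in[0,\infty].$$
This quantity is subadditive, and it is finite on $\mathcal S$.

The Grothendieck property, the density of the span of $\mathcal S$, and the Dunford–Pettis theorem give the following.

> **(G)** Let $\nu_k\ll\lambda$ be a bounded sequence of signed measures with $\nu_k(f)\to0$ for all $f\in\mathcal S$. Then the densities of the $\nu_k$ are weakly null in $L_1(\lambda)$ and uniformly integrable. In particular, $|\nu_k|(Z_k)\to0$ whenever $\lambda(Z_k)\to0$.

Thus $(r_n)$ is weakly null and uniformly integrable, with $\|r_n\|_1=1$. Choose $0<\delta\le1/5$ such that $\lambda(B)\le\delta$ implies $\int_B|r_n|\,d\lambda\le1/10$ for all $n$. For $j\ge1$ put $\theta_j=2^{-j-1}\delta$, and let $p_j$ be the corresponding value of $p$.

### Step 1. Frames

**Claim 1.** *There are $(\theta_j,m_j)$-frames $(\rho_j,(A_{j,i})_i,(R_{j,i})_i)$ such that $\theta_jm_j\ge j$, the sets $H_j=\bigcup_iA_{j,i}$ are pairwise disjoint, $R_{j,i}\ge1/3$ on $A_{j,i}$, and*
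$$\Big|\int fR_{j,i}\,d\rho_j\Big|\le\frac{p_j\theta_j^2}{m_j}\,\|f\|_*\qquad(f\in L_\infty(\lambda)).\tag{10}$$

*Proof.* Write $r_n=s_n|r_n|$ with $s_n:K\to\{-1,1\}$, and put $k_n(x,y)=s_n(x)r_n(y)$. This sequence is uniformly integrable in $L_1(\lambda\otimes\lambda)$, and its integrals over rectangles tend to zero. So it is weakly null.

We need a uniform form of the weak Banach–Saks property:

> For every $\gamma>0$ there is $d$ such that there are sets $F\subseteq\mathbb N$ of size $d$, with $\min F$ arbitrarily large, satisfying $\|\frac1d\sum_{n\in F}k_n\|_1\le\gamma$.

To prove it, choose $M$ so that the truncations $k_n'$ of $k_n$ at $\pm M$ satisfy $\|k_n-k_n'\|_1\le\gamma/3$. Along a subsequence, $k_n'$ converges weakly in $L_2$ to some $k'$. Since $(k_n)$ is weakly null, $\|k'\|_1\le\gamma/3$. The vectors $k_n'-k'$ have $L_2$-norm at most $2M$ and are weakly null along that subsequence. So we can choose $d$ of them, arbitrarily far out, with pairwise inner products at most $M^2/d$. Their average has squared $L_2$-norm at most $5M^2/d$. Any $d\ge45M^2/\gamma^2$ therefore works.

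Suppose the frames before the $j$-th have been chosen. The set $B=\bigcup_{j'<j}H_{j'}$ has $\lambda(B)\le2\sum_{j'}\theta_{j'}=\delta$. Write $\theta=\theta_j$, and let $\zeta$ be the corresponding parameter. Make the following choices, in this order:

1. Take $d$ as above for $\gamma=\zeta\delta$.
2. Take an integer $m=m_j\ge\max(2^d,j/\theta)$.
3. Take $F$ as above, so far out that for all $n\in F$
$$\|\mu_n\|^{-1}\le p_j\theta^2/m\qquad\text{and}\qquad\int_{K_a}|r_n|\,d\lambda\le1/10.$$

Here $K_a$ is the countable set of points of positive $\lambda$-measure. The last requirement can be met because $(r_n)$ is uniformly integrable and tends to zero at every point of $K_a$.

Put
$$\bar r=\frac1d\sum_{n\in F}|r_n|,\qquad\bar k=\frac1d\sum_{n\in F}k_n,\qquad\rho=\frac{1+\bar r}2\,\lambda,\qquad R_x(y)=\frac{\bar k(x,y)}{1+\bar r(y)}.$$
Then $\rho$ is a probability measure, $\lambda\le2\rho$, and $|R_x|\le1$. Moreover
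$$R_x\rho=\frac1{2d}\sum_{n\in F}s_n(x)\frac{\mu_n}{\|\mu_n\|},$$
so each $R_x$ satisfies (10). By Markov's inequality, the set $B'=\{x:\int|R_x|\,d\rho>\zeta\}$ has $\lambda(B')\le\delta$.

Let $K'=\{\bar r\ge1/2\}\setminus(B\cup B'\cup K_a)$. Then $\int_{K'}\bar r\,d\lambda\ge1-\frac12-\frac3{10}=\frac15$, so $\rho(K')\ge1/10\ge2\theta$. The Radon measure $\rho$ is nonatomic on $K'$.

The signs $(s_n)_{n\in F}$ divide $K'$ into at most $2^d\le m$ cells. Cut each cell into pieces of measure $\theta/m$ and a remainder of smaller measure. The remainders have total measure at most $\theta$, so we obtain at least $m$ pieces $A_1,\dots,A_m$.

The function $R_x$ is the same for all $x\in A_i$; call it $R_i$. For $y\in A_i$ we have $R_i(y)=\bar r(y)/(1+\bar r(y))\ge1/3$. This is the required frame. ∎

### Step 2. Three families of probes

This is the only step that uses (R). For finite sets of integers, $J<J'$ means $\max J<\min J'$.

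**Claim 2.** *For each $s\in\{0,1,2,3\}$ there are:*

- *laws $P^1,\dots,P^s$ of random functions, and constants $c\in(0,1]$ and $C<\infty$;*
- *nonempty finite sets $J_1<J_2<\cdots$ of positive integers, and weights $w_j>0$ with $\sum_{j\in J_k}w_j=1$ for every $k$;*
- *for each $j\in\bigcup_kJ_k$ and $1\le t\le s$, a probe for the $j$-th frame, with law $Q_j^t$ and difference $D_j^t$,*

*such that the following hold.*

- (i) *For each $f\in\mathcal S$, we have $\|fg^1\cdots g^s\|_*<\infty$ for $P^1\otimes\dots\otimes P^s$-almost all $(g^1,\dots,g^s)$.*
- (ii) *For every $k$, we have $\sum_{j\in J_k}w_j\,Q_j^1\otimes\dots\otimes Q_j^s\le C\,P^1\otimes\dots\otimes P^s$.*
- (iii) *The functions $h_j=\sum_i\mathbf 1_{A_{j,i}}R_{j,i}\prod_{t\le s}\widehat D^t_{j,i}$ satisfy $\int|h_j|\,d\rho_j\ge c\theta_j$.*

*Proof.* For $s=0$, read empty products as $1$ and take $J_k=\{k\}$, $w_k=1$, $C=1$ and $c=1/3$.

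Suppose the data are given for $s$. Note that $|h_j|\le\mathbf 1_{H_j}$, and that $j\ge k$ for $j\in J_k$.

*The new law.* Identify $\mathbf C$ with $\prod_j\{-1,1\}^{m_j}$. For $v\in\{-1,1\}^{m_j}$ and $e=(e_j)_j\in\mathbf C$ define signed measures
$$\sigma_j^v=\frac1{\theta_j}\sum_iv_i\mathbf 1_{A_{j,i}}h_j\,\rho_j,\qquad\nu_k^e=\sum_{j\in J_k}w_j\,\sigma_j^{e_j}.$$
By (iii) and the disjointness of the $H_j$, all of these have norm in $[c,1]$. The measure $\nu_k^e$ is concentrated on $\bigcup_{j\ge k}H_j$, whose $\lambda$-measure tends to zero. By (G), for each $e$ we can choose $\Phi(e)\in\mathcal S$ with
$$\limsup_k|\nu_k^e(\Phi(e))|>0.$$
Apply (R) to $\Phi:\mathbf C\to L_2(\lambda)$. Let $(e,g)$ be a random pair with law $\pi$, and let $P^{s+1}$ be the law of $g$.

We use (R) with $\mathcal E=L_2(\Sigma)$, where $\Sigma$ is a countably generated $\sigma$-algebra of Borel sets. We take $\Sigma$ large enough that the following have $\Sigma$-measurable versions:

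- all members of $\mathcal H_0$;
- all the $r_n$, and the countably many densities of the $\sigma_j^v$ with respect to $\lambda$;
- all members of separable sets carrying $P^1,\dots,P^s$.

The projection $P_{\mathcal E}$ is conditional expectation. So it preserves $\mathcal U$ and the values of every $\nu_k^e$. Applying (R) to the Borel set $\{(e,h):h\in\mathcal E\cap\mathcal U,\ \limsup_k|\nu^e_k(h)|>0\}$, we get
$$g\in\mathcal U\quad\text{and}\quad\limsup_k|\nu_k^e(g)|>0\qquad\text{almost surely}.\tag{11}$$

*Verification of (i).* Fix $f\in\mathcal S$, and enlarge $\Sigma$ so that $f$ is measurable. Let
$$W_f=\{h\in\mathcal E\cap\mathcal U:\ \|fg^1\cdots g^sh\|_*<\infty\text{ for }P^1\otimes\dots\otimes P^s\text{-almost all }(g^1,\dots,g^s)\}.$$
This set is Borel, because $(g^1,\dots,g^s,h)\mapsto\|fg^1\cdots g^sh\|_*$ is lower semicontinuous on $\mathcal U^{s+1}$.

For every $e\in\mathbf C$ we have $f\Phi(e)\in\mathcal S$. By the choice of $\Sigma$ and the inductive hypothesis,
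$$\|fg^1\cdots g^s\,P_{\mathcal E}\Phi(e)\|_*=\|f\Phi(e)\,g^1\cdots g^s\|_*<\infty$$
almost surely. Thus $P_{\mathcal E}\Phi(e)\in W_f$ for every $e$. By (R), $g\in W_f$ almost surely. Fubini's theorem gives (i) for $s+1$.

*The new blocks and weights.* By (11), there are a sign $\varsigma$ and $\beta\in(0,1)$ such that
$$\mathbb P\big(\varsigma\,\nu_k^e(g)\ge2\beta\text{ for infinitely many }k\big)>2\beta.$$
Choose $k_0$ with $\sum_{k\ge k_0}2^{-k}\le\beta$ and $3\sqrt{\theta_{k_0}}\le\beta/2$. There are finite sets $N_1<N_2<\cdots$ above $k_0$ such that, for each $l$, the union of the events $\{\varsigma\nu_k^e(g)\ge2\beta\}$, $k\in N_l$, has probability greater than $2\beta$.

Within each $N_l$, make these events disjoint. This gives events $U_k\subseteq\{\varsigma\nu_k^e(g)\ge2\beta\}$. Delete from $N_l$ every $k$ with $\mathbb P(U_k)<2^{-k}$. We still have $\sum_{k\in N_l}\mathbb P(U_k)\ge\beta$.

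For $k\in N_l$ put
$$J_k^*=\big\{j\in J_k:\ \big|\mathbb E[\sigma_j^{e_j}(g)\mid U_k]\big|\ge\beta\big\}.$$
The absolute values appearing here are at most $1$, and their $w$-average over $J_k$ is at least $2\beta$. Hence $\sum_{j\in J_k^*}w_j\ge\beta$. Define the new blocks and weights by
$$J_l'=\bigcup_{k\in N_l}J_k^*,\qquad w_j'=\frac{w_j\,\mathbb P(U_k)}{z_l}\quad(j\in J_k^*,\ k\in N_l),$$
where $z_l\ge\beta^2$ is the normalizing constant.

*The new probes.* Let $j\in J_k^*$. Conditionally on $U_k$, the vector $e_j$ takes each value with probability at most $2^k2^{-m_j}\le2^{\theta_jm_j}2^{-m_j}$. Apply Lemma 3.1 to $(e_j,g)$ under $\mathbb P(\,\cdot\mid U_k)$. We obtain a probe $(\varepsilon,g,\tilde g)$ whose law $Q_j^{s+1}$ is the law of $g$ given $U_k$.

The events $U_k$, $k\in N_l$, are disjoint. So (ii) for $s$ gives
$$\begin{aligned}
\sum_{j\in J_l'}w_j'\,Q_j^1\otimes\dots\otimes Q_j^{s+1}
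&\le\frac C{\beta^2}\sum_{k\in N_l}P^1\otimes\dots\otimes P^s\otimes\mathbb P(\{g\in\cdot\}\cap U_k)\\
&\le\frac C{\beta^2}\,P^1\otimes\dots\otimes P^{s+1}.
\end{aligned}$$
This is (ii) for $s+1$.

Finally, let $h_j'$ be the function in (iii) for $s+1$. Since $\tilde g$ is independent of $\varepsilon$,
$$\frac1{\theta_j}\int h_j'\,d\rho_j=\mathbb E\,\sigma_j^\varepsilon(g-\tilde g)=\mathbb E\,\sigma_j^\varepsilon(g),$$
where the expectations are taken on the space of the probe. Also
$$|\sigma_j^\varepsilon(g)-\sigma_j^{e_j}(g)|\le\frac1{m_j}\sum_i|\varepsilon_i-e_{j,i}|.$$
By Lemma 3.1 and the definition of $J_k^*$, we get $\theta_j^{-1}\int|h_j'|\,d\rho_j\ge\beta-3\sqrt{\theta_j}\ge\beta/2$. So (iii) holds with $c=\beta/2$. ∎

### Step 3. The contradiction

Take the data of Claim 2 for $s=3$, and consider only those $k$ with $\theta_k\le c^2/800$.

For $j\in J_k$, realize the three probes independently on a probability space $(\Omega_j,\mathbb P_j)$. By (iii), Proposition 3.3 applies. It gives an operator $\Psi_j$ of the form (5), a set $Z_j$, and a function $f_j^*$.

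Let $\Omega^{(k)}$ be the disjoint union of the spaces $\Omega_j$, $j\in J_k$, with the probability measure $\mathbb P^{(k)}=\sum_jw_j\mathbb P_j$. Define $\Psi^{(k)}f=\Psi_jf$ on $\Omega_j$. This operator has an integrable kernel, as Lemma 3.4 requires.

Consider $f_0=\sum_{j\in J_k}\pm f_j^*$ with independent uniform signs. The sets $H_j$ are disjoint, so $|f_0|\le1$. At each point of $\Omega_j$, the inequality $|\Psi_jf_0|\ge|\Psi_jf_j^*|$ holds for at least half of the choices of signs. By Proposition 3.3(a), some choice satisfies
$$\mathbb E\min(1,|\Psi^{(k)}f_0|)\ge\frac12\cdot\frac c4\cdot\frac{c^2}{100}=:b.$$
Lemma 3.4 now gives measures $\nu_k\ll\lambda$ that satisfy (8) for $\Psi^{(k)}$, with $b/7\le\|\nu_k\|\le\sqrt2$.

*The measures $\nu_k$ concentrate on small sets.* Put $Z^{(k)}=\bigcup_{j\in J_k}Z_j$. Then $\lambda(Z^{(k)})\le2\sum_{j\ge k}\theta_j$. By Proposition 3.3(b) and the first bound in (8), $|\nu_k|(K\setminus Z^{(k)})\le\sqrt{\theta_k}$. Therefore
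$$\lambda(Z^{(k)})\to0\qquad\text{and}\qquad\liminf_k|\nu_k|(Z^{(k)})\ge b/7>0.\tag{12}$$

*The measures $\nu_k$ tend to zero on $\mathcal S$.* Fix $f\in\mathcal S$ and $\eta>0$. For $j\in J_k$, (5) and (10) give
$$|\Psi_jf|\le\theta_j\,\|fD_j^1D_j^2D_j^3\|_*.$$
The product $D_j^1D_j^2D_j^3$ is a signed sum of eight products of three random functions. Each of these eight triples has law $Q_j^1\otimes Q_j^2\otimes Q_j^3$. By (ii) and $\theta_j\le\theta_k$,
$$\mathbb P^{(k)}\big(|\Psi^{(k)}f|>\eta\big)\le8C\,(P^1\otimes P^2\otimes P^3)\Big(\|fg^1g^2g^3\|_*>\frac\eta{8\theta_k}\Big).$$
By (i), the right side tends to zero. The second bound in (8) gives $\limsup_k|\nu_k(f)|\le\eta$. Since $\eta$ was arbitrary, $\nu_k(f)\to0$.

So the bounded sequence $(\nu_k)$ tends to zero on $\mathcal S$ and satisfies (12). This contradicts (G), and Theorem B is proved. ∎

## 5. Consequences

*Proof of Theorem A.* By Proposition 2.1, (R) holds in both situations. Let $\mathbb B$ have the Grothendieck property. Put $K=\mathrm{St}(\mathbb B)$, and let $\mathcal S$ be the set of indicators of clopen subsets of $K$. This set is closed under products and has dense linear span. Bounded finitely additive measures on $\mathbb B$ correspond isometrically to Radon measures on $K$. By Theorem B, $\mathbb B$ has the Nikodym property.

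The extension in situation (1) satisfies $\neg$CH and the negation of (T). The model of Głodkowski and Widz [4] satisfies $\neg$CH and contains a witness to (T) of size $\omega_1$. This proves both independence assertions. ∎

**Corollary 5.1.** *Assume (R). If $C(K)$ is Grothendieck, then every dense subalgebra $\mathcal A$ of $C(K)$ is barrelled.*

*Proof.* The set $\mathcal S=\{f\in\mathcal A:0\le f\le1\}$ is closed under products. Its closure contains the nonempty open set $\{f\in C(K):0<f<1\}$, so its span is dense. By Theorem B, every pointwise bounded subset of $\mathcal A^*=C(K)^*$ is norm bounded. For a normed space this is equivalent to being barrelled. ∎
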